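# The capacity of the relay channel is uncomputable

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that no algorithm approximates the capacity of a discrete memoryless three-node relay channel to within any fixed additive constant. This holds for primitive relay channels with rational transition probabilities and conditionally independent outputs, and therefore also for primitive diamond channels. In particular, no single-letter or finite-letter formula with computable cardinality bounds gives these capacities, and no computable sequence of upper bounds converges to them. The proof is a reduction from the sofic value of subgroup tests, which Bowen, Chapman, Lubotzky and Vidick showed to be uncomputable.

## 1. Introduction

### 1.1 Results

A *primitive relay channel* consists of a memoryless channel $p(y,z|x)$ on finite alphabets and a link rate $R_0$. The source sends $X^n$. The relay sees $Z^n$ and sends an index $J$ taking at most $2^{nR_0}$ values. The destination decodes from $(Y^n,J)$. The capacity $C$ is the supremum of the rates achievable with vanishing average error probability.

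The channel has *product form* if $p(y,z|x)=p(y|x)p(z|x)$. It is *rational* if its transition probabilities and link rate are rational. In a *primitive diamond channel*, $Y^n$ also reaches the destination through a rate-limited relay.

**Theorem 1.** *There is an algorithm that, given a Turing machine $M$, outputs an integer $Q$ and a rational product-form primitive relay channel with integer link rate, such that*
$$C\ge Q+1\ \text{ if $M$ halts},\qquad C\le Q\ \text{ if $M$ does not halt}.$$

A real function $G$ of the channel is *upper semicomputable* if an algorithm, given the channel, lists rationals whose infimum is $G$. Every computable function has this property.

**Corollary 2.** *Consider rational channels in any one of these classes: product-form primitive relay channels, product-form primitive diamond channels, or general discrete memoryless relay channels. If $G$ is upper semicomputable, then $|G-C|$ is unbounded on the class.*

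The usual formulas of network information theory maximize a minimum of information expressions, subject to Markov conditions and non-strict information inequalities. If the auxiliary alphabets have computably bounded size, compactness makes such a formula upper semicomputable. The same holds for its $k$-letter extension, for any computable $k$, and for the infimum of a computable sequence of such formulas. By Corollary 2, each of these misses capacity by arbitrarily many bits on some channels.

The alphabets in Theorem 1 grow with $M$. The theorem makes no claim about particular channels, such as the Gaussian or binary symmetric ones.

### 1.2 Previous work

The relay channel was introduced by van der Meulen [1]. Cover and El Gamal [2] proved the cut-set bound and the decode-forward and compress-forward bounds. Cover's question about the critical link rate [3] was answered for Gaussian channels by Wu, Barnes and Özgür [4] and for discrete channels by Liu [5]. El Gamal, Gohari and Nair [6] strengthened the cut-set bound for general relay channels.

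Schein [7] studied diamond networks. Upper bounds for the primitive diamond channel were given by Wu, Özgür, Peleg and Shamai [8] and improved by Gündüz, Liu and Liu [9], who ask for tighter ones. Corollary 2 shows that no computable upper bound is tight throughout their model. A recently proposed capacity formula for the relay channel was refuted by Shiu [10].

Körner [11] raised the general question of what single-letter characterizations mean. Capacity is known to be uncomputable for channels with memory [12]. Exact solvability of network coding problems is undecidable when the network is part of the input [13, 14]. Agarwal [15] asked whether approximating capacity can be uncomputable for memoryless networks. Theorem 1 shows that three nodes suffice. Li's first-order capacity formulas [16] are consistent with this, since their auxiliary variables have no cardinality bounds.

### 1.3 The undecidable problem

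A *test* $\mathcal T=(\Sigma,\mathcal K,D)$ consists of a finite set $\Sigma$ of generators, a finite set $\mathcal K$ of words in the generators and their inverses, and a function $D:\{0,1\}^{\mathcal K}\to[0,1]\cap\mathbb Q$. An *action* $\sigma$ assigns a permutation $\sigma_g$ of $[n]$ to each generator, and hence a permutation $\sigma_w$ to each word. Put
$$\operatorname{val}(\sigma)=\frac1n\sum_{i=1}^n D\big((\mathbf 1[\sigma_w(i)=i])_{w\in\mathcal K}\big),\qquad \operatorname{val}(\mathcal T)=\sup_{n,\sigma}\operatorname{val}(\sigma).$$
This is the sofic value of a subgroup test [17], with $D$ the average of its challenges.

**Theorem 3 (Bowen–Chapman–Lubotzky–Vidick [17], Bowen–Chapman–Vidick [18]).** *From a Turing machine $M$ one can compute a test $\mathcal T_M$ and a rational $\varepsilon_M>0$ such that $\operatorname{val}(\mathcal T_M)=1$ if $M$ halts, and $\operatorname{val}(\mathcal T_M)\le1-\varepsilon_M$ otherwise.*

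This is the main theorem of [18], which strengthens $\mathrm{MIP}^*=\mathrm{RE}$ [19], composed with the reduction from games to tests in [17]. It is our only input beyond textbook results.

### 1.4 Outline and conventions

The $n$ channel uses, called *sites*, will be the points on which the permutations act.

- Section 2 constructs two channels whose pairwise interaction rewards only designated pairs of almost identical bits.
- Section 3 uses this interaction to encode a test.
- Section 4 realizes the interaction in a problem where one receiver decodes and another bets on the transmitted symbols.
- Section 5 turns the bets into a relay's decisions about which packets to forward.

Logarithms are base 2, and $h_2$ is the binary entropy function. Real numbers produced by algorithms are computable reals. Implied constants never depend on the blocklength or the input law, and they can be computed from the data already fixed. Thus every choice of a "sufficiently large" or "sufficiently small" parameter is effective.

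## 2. A pair interaction that rewards matching bits

Let $A,B$ be channels on an alphabet $\mathcal X$. We use the same letters for their outputs. For a law $\pi$ of $X$ and a law $\nu$ of $(X_1,X_2)$, define
$$\varphi(\pi)=I(X;B)-I(X;A),$$
$$\Gamma(\nu)=I(A_1;B_2)+I(B_1;A_2)-I(A_1;A_2)-I(B_1;B_2).$$
Here $A_i,B_i$ are outputs for the input $X_i$, with independent noise. The function $\Gamma$ is bounded and vanishes on product laws.

If $\varphi$ is convex, then $A$ is less noisy than $B$ [20]. That is, whenever $U-X-(A,B)$ is a Markov chain,
$$I(U;A)-I(U;B)=\mathbb E\,\varphi(P_{X|U})-\varphi(P_X)\ge0.\tag{1}$$
A *convex ridge sum* is a finite sum $\sum_j c_j(\mathbb E_\pi\psi_j)$, where each $\psi_j$ is a function on $\mathcal X$ and each $c_j$ is continuous and convex.

Let $\Lambda=\{0\}\cup\{s^+,s^-:1\le s\le m\}$. We call $s$ a *wire* with *ends* $s^\pm$. A *probe channel* on $\{\pm1\}^\Lambda$ draws $(f,t)\in\Lambda\times([0,\frac13]\cap\mathbb Q)$ from a fixed rational distribution with finite support. It outputs $(f,t,\xi)$, where $\xi$ is a random sign with mean $tx_f$.

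**Lemma 4.** *Given integers $m,q\ge1$ and a rational $\theta_0>0$, one can compute $\theta\in(0,\theta_0)$, $c>0$ and probe channels $A,B$ such that $\varphi$ is a convex ridge sum and*
$$\Gamma(\nu)=-c\sum_{f,f'\in\Lambda}v^2\,G_{ff'}(a,b,v).$$
*In each term, $a=\mathbb EX_{1,f}$, $b=\mathbb EX_{2,f'}$ and $v=\operatorname{Cov}(X_{1,f},X_{2,f'})$. For all $a,b\in[-1,1]$ and $v^2\le(1-a^2)(1-b^2)$:*

- **(K1)** *$|G_{ff'}-1|\le\theta^2$, unless $f$ and $f'$ are ends of the same wire.*
- **(K2)** *$G_{ff}\ge32\theta$ if $f$ is an end of a wire.*
- **(K3)** *If $f,f'$ are opposite ends of a wire, then $G_{ff'}\ge1-(1+\theta)|v|^q-\theta^2$ and $|G_{ff'}(0,0,\pm1)+\theta|\le\theta^2$.*

**Proof.** *Step 1: a bilinear formula.* For functions holomorphic near the disc $|z|\le2$, let $\|\cdot\|$ be the supremum norm on that disc, and put
$$\mathcal B[u,\tilde u](a,b,v)=\sum_{k\ge0}\frac{2(-v)^k}{k!\,(k+2)!}\,u^{(k)}(a)\,\tilde u^{(k)}(b).$$
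Cauchy's estimate $|u^{(k)}(a)|\le k!\,\|u\|$ gives
$$|\mathcal B[u,\tilde u]|\le2\|u\|\|\tilde u\|\quad\text{on }[-1,1]^3.\tag{2}$$

Let $u_t(x)=t^2/(1-t^2x^2)$, so that
$$u_t^{(k)}(a)=\frac{(-1)^kk!}2\sum_{\xi=\pm1}\frac{(\xi t)^{k+2}}{(1+\xi ta)^{k+1}}.$$
Probe two signs with means $a,b$ and covariance $v$, using parameters $t,t'$. The joint law of the outputs $\xi,\xi'$ is the product of its marginals times $1+z$, where
$$z=\frac{\xi\xi'tt'v}{(1+\xi ta)(1+\xi't'b)},\qquad |z|\le\tfrac14.$$
Expanding $(1+z)\ln(1+z)-z=\sum_{k\ge0}\frac{(-z)^{k+2}}{(k+1)(k+2)}$ gives
$$I(\xi;\xi')=\frac{v^2}{2\ln2}\,\mathcal B[u_t,u_{t'}](a,b,v).\tag{3}$$

*Step 2: ideal functions.* Poisson's integral for Bessel functions gives
$$\beta(z):=\sum_{k\ge0}\frac{2z^k}{k!\,(k+2)!}=\frac8{3\pi}\int_{-1}^1e^{2y\sqrt z}(1-y^2)^{3/2}\,dy.$$
Thus $|\beta(z)|\le1$ for $z\le0$, and $\beta(z)=e^{(2+o(1))\sqrt z}$ as $z\to+\infty$. Writing cosines as sums of exponentials, we get
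$$\mathcal B[\cos\omega x,\cos\omega'x]=\tfrac12\cos(\omega a+\omega'b)\,\beta(\omega\omega'v)+\tfrac12\cos(\omega a-\omega'b)\,\beta(-\omega\omega'v).\tag{4}$$

For a large integer $\Omega$, set $\theta=\Omega^{-3}$, $\omega_s=s\Omega$ and $\epsilon_s=\sqrt{2(1+\theta)/\beta(\omega_s^2)}$. Define
$$\hat u_0=1,\qquad \hat u_{s^\pm}(x)=1\pm\epsilon_s\cos\omega_sx,\qquad \hat G_{ff'}=\mathcal B[\hat u_f,\hat u_{f'}].$$
Each $\epsilon_s$ is exponentially small in $\Omega$. For $s\ne s'$, so is
$$\epsilon_s\epsilon_{s'}\beta(\omega_s\omega_{s'})=\exp\big(-((\sqrt s-\sqrt{s'})^2+o(1))\,\Omega\big).$$
Hence $\hat G_{ff'}=1+o(\theta^2)$ uniformly in the cases covered by (K1).

If $f,f'$ are ends of wire $s$, then (4) gives
$$\hat G_{ff'}=1\pm(1+\theta)\cos\big(\omega_s(a+b\operatorname{sgn}v)\big)\frac{\beta(\omega_s^2|v|)}{\beta(\omega_s^2)}+o(\theta^2),$$
with the plus sign exactly when $f=f'$. The first $q$ terms of the series for $\beta(\omega_s^2|v|)$ are polynomially bounded in $\Omega$, so the ratio is at most $|v|^q+o(\theta^2)$. This proves (K3) for $\hat G$, with errors $o(\theta^2)$.

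For (K2), only a negative cosine needs attention. In that case $\max(|a|,|b|)\ge1/(2\omega_s)$, so $|v|\le1-1/(8\omega_s^2)$. For large $\Omega$,
$$\hat G_{ff}\ge\frac1{8\omega_s^2}-\theta-o(\theta^2)\ge33\theta.$$
Fix $\Omega$ so large that, in addition, $\theta<\theta_0$, all the errors are below $\theta^2/2$, and all $\epsilon_s\le\frac12$.

*Step 3: realization by channels.* The closed span of $\{u_t:t\in(0,\frac13]\cap\mathbb Q\}$ contains every monomial $x^{2j}$. To see this inductively, subtract the lower-order terms from $u_t=\sum_it^{2i+2}x^{2i}$, divide by $t^{2j+2}$, and let $t\to0$. The closed span therefore contains each $\hat u_f$.

By (2), a search finds finite rational combinations $\tilde u_f=\sum_tc_{f,t}u_t$ that are nonnegative on $[-1,1]$ and for which $G_{ff'}:=\mathcal B[\tilde u_f,\tilde u_{f'}]$ is within $\theta^2/2$ of $\hat G_{ff'}$.

Take an integer $H\ge\sum_{f,t}|c_{f,t}|$. Let $A$ choose $(f,t)$ with probability $c_{f,t}^+/H$, and let $B$ choose it with probability $c_{f,t}^-/H$. Put the remaining mass at $t=0$. By (3), $\Gamma$ has the stated form with $c=1/(2H^2\ln2)$. Finally, $\varphi$ is a sum of functions of the means $\mathbb E_\pi x_f$, whose second derivatives are $\tilde u_f/(H\ln2)\ge0$. ∎

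## 3. Encoding a test

Given $A,B$ and a polynomial $\kappa$ on the simplex of laws on $\mathcal X$, define for each law $\mu$ on $\mathcal X^n$
$$\Phi(\mu)=\sum_{i<j}\Gamma(\mu_{ij})+\sum_i\kappa(\mu_i).$$
Subscripts denote marginals. Call $\mu$ *$d$-local* if some graph on $[n]$ of maximum degree at most $d$ has the following property: disjoint sets of sites with no edge between them are independent. When $\mathcal X$ is a group, a *translate* of $\mu$ is its image under multiplication by an element of $\mathcal X^n$.

**Proposition 5.** *Given a test $\mathcal T$ and a rational $\varepsilon>0$, one can compute a subgroup $\mathcal X\le\{\pm1\}^\Lambda$, probe channels $A,B$ whose $\varphi$ is a convex ridge sum, a polynomial $\kappa$, an integer $d$, and reals $\alpha>0$ and $\alpha_0$ with the following properties. Write $V=\alpha_0+\alpha\operatorname{val}(\mathcal T)$.*

*(a) $\Phi(\mu)\le n(V+\alpha\varepsilon)$ for every $n$ and every $\mu$ on $\mathcal X^n$.*

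*(b) For some $n$, there is a $d$-local law on $\mathcal X^n$ all of whose translates satisfy $\Phi\ge n(V-\alpha\varepsilon)$.*

### 3.1 Construction

Words need not be reduced, so we may assume that they are nonempty.

We may also assume that $\operatorname{val}(\mathcal T)$ is approached by actions in which no generator has a fixed point. Add a generator $z$ and replace each old generator $g$ by $zg$ in all words. An action of the new generators induces an action of the old ones with the same value. Conversely, an old action $\sigma$ has the same value as the action on $[n]\times\mathbb Z_2$ given by $g(i,b)=(\sigma_gi,b+1)$ and $z(i,b)=(i,b+1)$.

Create one *reference wire* for each generator $g$, also denoted $g$. Number the letters of each word in the order in which they act. For each occurrence $(w,l)$ of a letter $g^{\pm1}$, create two *data wires* with label $g$. Write $g(s)$ for the label of $s$. Let $m$ be the number of wires and $m'$ the number of data wires.

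If the occurrence $(w,l)$ is the letter $g$ and has data wires $s,t$, put
$$\mathrm{out}_{w,l}(x)=x_{s^+}x_{t^+},\qquad \mathrm{in}_{w,l}(x)=x_{s^-}x_{t^-}.$$
For the letter $g^{-1}$, interchange these definitions. Let $\mathcal X$ be the subgroup defined by
$$\mathrm{out}_{w,1}(x)=x_0,\qquad \mathrm{out}_{w,l+1}(x)=\mathrm{in}_{w,l}(x)\qquad(w\in\mathcal K,\ 1\le l<|w|).\tag{5}$$
Put $\chi_w(x)=x_0\,\mathrm{in}_{w,|w|}(x)$. The data wires are meant to carry the bit $x_0$ along the path of $w$. Then $\chi_w$ detects whether the path returns to its start.

Let $N$ be a large integer. Apply Lemma 4 with $q=8N^3$ and $\theta_0=N^{-2}$, and set
$$\tau=\sqrt{\theta/N},\qquad \eta=\frac{\tau^2}{2N^2},\qquad \zeta=\frac{\tau^2}{\sqrt N},\qquad e_0=m\theta-2m'\tau^2.$$
Note that $\theta^2\le\tau^2/N$. Let $\tilde D$ be the multilinear extension of $D$. On $[0,1]^{\mathcal K}$ it takes values in $[0,1]$ and is 1-Lipschitz in each coordinate. Define
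$$\frac{\kappa(\pi)}c=\zeta\tilde D\Big(\big((\mathbb E_\pi\chi_w)^2\big)_w\Big)-(\mathbb E_\pi x_0)^2-\frac{\theta N^2}{\tau^4}\sum_{s\text{ data}}\Big((\mathbb E_\pi x_{s^+}x_{g(s)^+})^2-\tau^2\Big)^2.\tag{6}$$
Take $\alpha=c\zeta$ and $\alpha_0=ce_0$. In the rest of this section, implied constants depend only on $\mathcal T$.

### 3.2 Proof of (a)

The pair part of $\Phi/c$ has one term $-v^2G$ for each unordered pair of bits at different sites. Every term covered by (K1) or (K2) is nonpositive and may be discarded.

Call two bits *close* if their covariance satisfies $|v|\ge1-\eta$. Close bits have these properties:

- Their means have absolute value at most $\sqrt{2\eta}=\tau/N$.
- Up to sign, their centered versions are within $\tau/N$ in $L^2$.
- They agree up to a fixed sign, except with probability $O(\eta)$.

In particular, two bits that are close to a common third bit have $|v|\ge\frac12$.

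*Step 1: each wire defines a partial injection.* Fix a wire $s$. Form a bipartite graph on two copies of $[n]$, joining $i$ to $j\ne i$ when $X_{i,s^+}$ and $X_{j,s^-}$ are close. By (K3), each edge contributes at most $\theta+\theta^2$. Nonedges contribute at most zero, because $(1-\eta)^q\le e^{-4\theta}\le1-2\theta$.

Let $P$ count the unordered pairs of vertices with a common neighbor. By (K2), each such pair contributes at most $-8\theta$. A vertex $x$ of degree $d_x>0$ lies in at least
$$\max_{y\sim x}(d_y-1)\ge\sum_{y\sim x}\frac{d_y-1}{d_x}$$
such pairs. Hence
$$2P\ge\sum_{\text{edges }xy}\Big(\frac{d_y-1}{d_x}+\frac{d_x-1}{d_y}\Big).$$
Every edge that meets another edge adds at least $\frac12$ to this sum. There are therefore at most $4P$ such edges, and their contribution is cancelled by $-8\theta P$.

The remaining edges form a partial injection $\iota_s$ of $[n]$ without fixed points. The terms internal to wire $s$ total at most $(\theta+\theta^2)|\operatorname{dom}\iota_s|$.

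Call a site $i$ *regular* if it lies in every $\operatorname{dom}\iota_s$ and
$$|\mathbb EX_{i,s^+}X_{i,g(s)^+}|\ge\tau(1-1/N)\quad\text{for every data wire }s.$$
If this inequality fails, the last term of (6) is at most $-\theta$. So if $n_1$ sites are irregular, the internal terms of all wires and the last terms of (6) total at most
$$nm(\theta+\theta^2)-\theta n_1.\tag{7}$$

*Step 2: data wires follow their reference wires.* Let $i$ be regular, let $s$ be a data wire, and put $g=g(s)$. Then $|\operatorname{Cov}(X_{i,s^+},X_{i,g^+})|\ge\tau(1-2/N)$. Replacing a bit by a close bit changes the absolute covariance by at most $\tau/N$. So each of the pairs
$$\{X_{i,s^+},X_{\iota_g(i),g^-}\},\qquad\{X_{\iota_s(i),s^-},X_{i,g^+}\},\qquad\{X_{\iota_s(i),s^-},X_{\iota_g(i),g^-}\}$$
has $|v|\ge\tau(1-4/N)$. The first two pairs always involve two different sites. The third does so when $\iota_s(i)\ne\iota_g(i)$. By injectivity, no pair is listed twice as $(i,s)$ varies.

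Call a regular site *good* if $\iota_s(i)=\iota_{g(s)}(i)$ for all data wires $s$. Let $n_2$ regular sites fail to be good. By (K1), the listed pairs contribute at most
$$-(1-O(1/N))\,\tau^2\big(2m'(n-n_1)+n_2\big).$$
Add this to (7), use $\theta=N\tau^2$, and take $N>2m'$. The total is at most
$$ne_0-\tau^2(n_1+n_2)+O(n\tau^2/N).\tag{8}$$

*Step 3: reading the test.* Put
$$\Xi=\sum_{i<j}\operatorname{Cov}(X_{i,0},X_{j,0})^2+\sum_i(\mathbb EX_{i,0})^2.$$
The pairs with $f=f'=0$ and the middle terms of (6) contribute at most $-\Xi/2$.

Extend each $\iota_g$ to a permutation $\sigma_g$. For all but $O(n_1+n_2)$ sites $j$, the path of every $w\in\mathcal K$ from $i=\sigma_w^{-1}(j)$ to $j$ visits only good sites. At each step of such a path, "out" at the departure site equals "in" at the arrival site up to a fixed sign, except with probability $O(\eta)$. By (5), $\chi_w(X_j)$ agrees with $X_{i,0}X_{j,0}$ in the same sense. Therefore
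$$\big|(\mathbb E\chi_w(X_j))^2-\mathbf 1[i=j]\big|\le O(\eta)+2\cdot\mathbf 1[i\ne j]\big(\operatorname{Cov}(X_{i,0},X_{j,0})^2+(\mathbb EX_{j,0})^2\big).$$
The first terms of (6) thus total at most
$$\zeta n\operatorname{val}(\sigma)+\zeta\,O(n_1+n_2+\Xi+n\eta).$$
For large $N$, the errors involving $n_1+n_2$ and $\Xi$ are absorbed by (8) and by $-\Xi/2$. We obtain
$$\Phi(\mu)/c\le n\big(e_0+\zeta\operatorname{val}(\mathcal T)+O(\zeta/\sqrt N)\big).$$
This proves (a) for large $N$.

### 3.3 Proof of (b)

Choose an action $\sigma$ on $[n]$ with $\operatorname{val}(\sigma)\ge\operatorname{val}(\mathcal T)-\varepsilon/2$ in which no generator has a fixed point. Draw independent uniform signs $P_i$ and $M_{i,g}$, and set $X_{i,0}=P_i$.

On the labeled edge $(i,g)$ from $i$ to $\sigma_g(i)$, each wire $s$ belonging to $g$ carries one sign. This sign is the common value of $X_{i,s^+}$ and $X_{\sigma_g(i),s^-}$. The reference wire carries $M_{i,g}$.

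For each occurrence $(w,l)$ of $g^{\pm1}$, exactly one starting site $i_0$ has a $w$-path that uses this edge in step $l$. Using fresh randomness, draw a sign $\xi$ with conditional mean $\tau(1+P_{i_0})$. The two data wires of the occurrence carry
$$M_{i,g}\,\xi\qquad\text{and}\qquad M_{i,g}\,\xi P_{i_0}.$$
Their product is $P_{i_0}$. Hence (5) holds, and $\mathbb E\chi_w(X_j)=\mathbf 1[\sigma_w(j)=j]$.

All bits are unbiased. On a single labeled edge, each data wire has correlation $\tau$ with the reference wire, and two distinct data wires have correlation in $[0,2\tau^2]$. Because of the signs $M_{i,g}$, bits on different labeled edges are uncorrelated, and every wire bit is uncorrelated with every $P_j$. By (K1), (K3) and (6),
$$\frac{\Phi(\mu)}{cn}\ge m(\theta-\theta^2)-2m'\tau^2(1+\theta^2)-O(\tau^4)+\zeta\operatorname{val}(\sigma)=e_0+\zeta\operatorname{val}(\sigma)-O(\zeta/\sqrt N).$$
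Translation changes only the signs of the expectations used here, so every translate satisfies the same bound.

Finally, each site depends on $O(1)$ independent random seeds, and each seed affects $O(1)$ sites. So $\mu$ is $d$-local with $d=O(1)$. This proves (b) for large $N$. ∎

## 4. Communication with a betting observer

A *betting problem* consists of rational channels $p(y|x)$ and $p(z|x)$ and a finite list of payoffs $\ell_a:\mathcal X\times\mathcal Z\to\mathbb Q$. For a Markov chain $U-X^n-(Y^n,Z^n)$ with $U$ finite, put
$$\mathcal R(U)=\sum_{i=1}^n\sum_a\mathbb E\Big[\big(\mathbb E[\ell_a(X_i,Z_i)\mid Z^n,U]\big)^+\Big].$$
This is the best expected gain of an observer who sees $(Z^n,U)$ and may accept or decline each bet $(i,a)$. Write $\mathcal R$ when $U$ is constant, and define
$$F=\sup_{n,\,P_{X^n}}\frac1n\big(I(X^n;Y^n)+\mathcal R\big).$$
Conditioning on $U$ gives
$$I(X^n;Y^n|U)+\mathcal R(U)\le nF.\tag{9}$$
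If $I(U;Y^n)\ge I(U;Z^n)$, superposition coding gives the stronger inequality
$$I(U;Z^n)+I(X^n;Y^n|U)+\mathcal R(U)\le nF.\tag{10}$$

To prove (10), we may assume $I(U;Z^n)>0$. Draw a random codebook of sequences $U^b$ of rate $\rho<I(U;Z^n)$, and pass a uniformly chosen codeword through $P_{X^n|U}$. Both receivers decode the codeword with vanishing error probability as $b\to\infty$. Averaged over codebooks, the mutual information to $Y^{nb}$ is at least $b\rho+bI(X^n;Y^n|U)-o(b)$. Betting with the decoded codeword gains $b\mathcal R(U)-o(b)$. Some codebook attains the sum of these averages, which proves (10).

**Proposition 6.** *Given a test $\mathcal T$ and a rational $\varepsilon>0$, one can compute a betting problem and reals $\alpha'>0$ and $\alpha_0'$ such that*
$$|F-\alpha_0'-\alpha'\operatorname{val}(\mathcal T)|\le\alpha'\varepsilon.$$

**Proof.** Apply Proposition 5 with $\varepsilon/3$.

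*Step 1: adding slack.* By polarization, write
$$\kappa(\pi)=\sum_{j=1}^{j_0}\kappa_j(\mathbb E_\pi\psi_j),$$
with univariate polynomials $\kappa_j$ and functions $\psi_j:\mathcal X\to[-1,1]\cap\mathbb Q$. Define a channel $A^\circ$ that chooses $j\in\{0,\dots,j_0\}$ uniformly and reports it. It also outputs $x$ if $j=0$, and a random sign with mean $\psi_j(x)$ otherwise.

Modify the channels as follows. With a small rational probability $\lambda$, replace $A$ by $A^\circ$. With the same probability, replace $B$ by a constant. The outputs indicate whether a replacement occurred. Also multiply $\kappa$ by $(1-\lambda)^2$.

Expand the new $\Gamma$ according to the replacements. The cross terms are nonpositive by (1), so
$$\Gamma_{\rm new}\le(1-\lambda)^2\Gamma-\lambda^2I(A_1^\circ;A_2^\circ)\le(1-\lambda)^2\Gamma-\lambda'I(X_1;X_2),$$
where $\lambda'=\lambda^2/(j_0+1)^2$. Also $\Gamma_{\rm new}=\Gamma+O(\lambda)$ uniformly. Since both vanish on product laws, $\Phi$ changes by $O(\lambda n)$ on $d$-local laws.

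Fix $\lambda$ small enough, and from now on use the modified objects. With $\varepsilon_1=2\alpha\varepsilon/3$, we have
$$\Phi(\mu)+\lambda'\sum_{i<j}I(X_i;X_j)\le n(V+\varepsilon_1)\quad\text{for all }n,\mu.\tag{11}$$
The translates in Proposition 5(b) satisfy $\Phi\ge n(V-\varepsilon_1)$.

The new $\varphi$ is a convex ridge sum. For each $j\ge1$, it contains a function of $\mathbb E_\pi\psi_j$ with second derivative at least $\lambda/(j_0+1)$. Hence $\varphi+\delta\kappa$ is a convex ridge sum for all sufficiently small $\delta>0$.

*Step 2: the betting problem.* Take a small rational $\delta$. Let $Y$ be the output of $A$ with probability $\delta$, and an erasure $*$ otherwise. Define $Z$ from $B$ in the same way.

Piecewise linear interpolation approximates a convex function of one variable by a constant plus positive parts of affine functions. So we can compute functions $\ell_a':\mathcal X\to\mathbb Q$ and a constant $b_0$ with
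$$\Big|\sum_a(\mathbb E_\pi\ell_a')^+-b_0-\delta\varphi(\pi)-\delta^2\kappa(\pi)\Big|\le\delta^3\quad\text{for all }\pi.$$
Set $\ell_a(x,z)=\ell_a'(x)\mathbf 1[z=*]/(1-\delta)$. A subscript $-i$ will mean that site $i$ is omitted. For $X^n\sim\mu$, define
$$\Psi(\mu)=I(X^n;Y^n)-I(X^n;Z^n)+\sum_i\mathbb E\,(\delta\varphi+\delta^2\kappa)(P_{X_i|Z_{-i}}).$$
Then
$$I(X^n;Y^n)+\mathcal R=I(X^n;Z^n)+nb_0+\Psi(\mu)+O(n\delta^3).\tag{12}$$

*Step 3: interpolation.* We use a second-order form of the interpolation behind the Csiszár–Körner–Marton sum identity and the area theorem [21]. Independently at each site, let $O_i$ be $A_i$ with probability $\delta t$, let it be $B_i$ with probability $\delta(1-t)$, and let it be $*$ otherwise. The choice is part of the output. Put $h(t)=I(X^n;O^n)$ and
$$\bar\Gamma(t)=\sum_{i<j}\mathbb E\,\Gamma(P_{X_iX_j|O_{-ij}}),\quad \bar\kappa(t)=\sum_i\mathbb E\,\kappa(P_{X_i|O_{-i}}),\quad \bar I(t)=\sum_{i<j}I(X_i;X_j|O_{-ij}).$$

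If each site has its own parameter $t_i$, then $h$ is affine in each $t_i$. Differentiate, using
$$I(X_iX_j;A_iB_j)=I(X_i;A_i)+I(X_j;B_j)-I(A_i;B_j)$$
and its analogues, all conditioned on $O_{-ij}$. This gives
$$h'(t)=-\delta\sum_i\mathbb E\,\varphi(P_{X_i|O_{-i}}),\qquad h''(t)=2\delta^2\bar\Gamma(t).$$
Taylor's formula for $h(1)-h(0)-h'(0)$ now yields the exact identity
$$\delta^{-2}\Psi(\mu)=\bar\kappa(0)+\int_0^12(1-t)\,\bar\Gamma(t)\,dt.\tag{13}$$

*Step 4: upper bound.* Apply (11) to the conditional law of the erased sites given $O^n$, and average:
$$(1-\delta)^2(\bar\Gamma+\lambda'\bar I)+(1-\delta)\bar\kappa\le(1-\delta)\,n(V+\varepsilon_1).$$
Since $\bar\kappa=O(n)$, it follows that for every $t$,
$$\bar\Gamma+\lambda'\bar I+\bar\kappa\le n(V+\varepsilon_1+O(\delta)).\tag{14}$$

Next,
$$\bar\kappa'(t)=\delta\sum_{i\ne j}\mathbb E\big[\kappa(P_{X_i|O_{-ij},A_j})-\kappa(P_{X_i|O_{-ij},B_j})\big].$$
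Expand both terms around $P_{X_i|O_{-ij}}$. The constant terms cancel and the linear terms have mean zero. By Pinsker's inequality and data processing, the expected remainders are $O(I(X_i;X_j|O_{-ij}))$. Thus $|\bar\kappa'|\le O(\delta)\bar I\le\lambda'\bar I$ for small $\delta$. Integration by parts gives
$$\bar\kappa(0)=\int_0^1\big[2(1-t)\bar\kappa-(1-t)^2\bar\kappa'\big]dt\le\int_0^12(1-t)(\bar\kappa+\lambda'\bar I)\,dt.$$
With (13) and (14), this shows $\Psi(\mu)\le n\delta^2(V+\varepsilon_1+O(\delta))$. Let $C_Z$ be the capacity of $p(z|x)$. By (12),
$$F\le C_Z+b_0+\delta^2(V+\varepsilon_1+O(\delta)).$$

*Step 5: lower bound.* Let $\mu$ be $d$-local. If $i,j$ are adjacent in its graph, then $P_{X_iX_j|O_{-ij}}=\mu_{ij}$ unless another neighbor of $i$ or $j$ is unerased. That event has probability at most $2d\delta$. The same argument applies to single sites.

Nonadjacent sites remain conditionally independent unless they are joined by a path whose interior sites are all unerased. For each $i$, the expected number of such paths is at most $\sum_{l\ge1}d^{l+1}\delta^l=O(\delta)$. Hence (13) gives
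$$\Psi(\mu)=\delta^2\big(\Phi(\mu)+O(n\delta)\big).$$

Take $\mu$ from Proposition 5(b). Let $U$ be uniform on $\mathcal X^n$, and draw $X^n$ from the translate of $\mu$ by $U$. Then $X^n$ is uniform. Translating the input of $p(z|x)$ permutes its outputs, so the uniform input achieves $C_Z$. Therefore
$$I(U;Z^n)=nC_Z-I(X^n;Z^n|U).$$
Applying (1) conditionally, one site at a time, gives $I(U;Y^n)\ge I(U;Z^n)$. Now (10), with (12) applied to each translate, gives
$$F\ge C_Z+b_0+\delta^2(V-\varepsilon_1-O(\delta)).$$

Choose $\delta$ so that the $O(\delta)$ terms are at most $\alpha\varepsilon/3$. Take $\alpha'=\delta^2\alpha$ and $\alpha_0'=C_Z+b_0+\delta^2\alpha_0$. ∎

## 5. From bets to relaying

**Proposition 7.** *Given a betting problem with value $F$ and a rational $\varepsilon>0$, one can compute a rational product-form primitive relay channel and a rational $b_1$ such that $|C-b_1-F|\le\varepsilon$.*

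### 5.1 Construction

Rescale the payoffs, pad the list with zero payoffs, and repeat the list. We may then assume that there are $k$ payoffs with $|\ell_a|\le1$, that at least $3k/4$ of them vanish identically, and that the original gain is
$$\mathcal R(U)=\frac Kk\sum_{i,a}\mathbb E\Big[\big(\mathbb E[\ell_a(X_i,Z_i)\mid Z^n,U]\big)^+\Big].$$
The integer $K$ is fixed, while $k$ can be arbitrarily large. In this section, implied constants depend only on the original betting problem.

Choose a large $k$, then a small rational $\gamma>0$, then a large integer $L$. Put
$$r=\frac{2K}{\gamma L}\le\frac14,\qquad R_0=\frac{rL}3,\qquad b_1=\frac{kL}2+(1-\gamma)R_0.$$

The input is $(x,w)$, where $w=(w_1,\dots,w_k)$ consists of $k$ packets of $L$ bits each. The two outputs use independent noise.

- **Destination.** It receives $Y\sim p(\cdot|x)$. With probability $\frac12$ it also receives all of $w$.
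- **Relay.** It receives $Z\sim p(\cdot|x)$. With probability $r$ it also receives an *offer* $(a,V)$, where $a$ is uniform on $[k]$. With probability $\frac\gamma2(1-\ell_a(x,Z))$ the offer is *corrupt*, and $V$ is a fresh uniform $L$-bit string. Otherwise $V=w_a$. The relay is not told whether the offer is corrupt.

Write $X,W,Y,Z$ for blocks of length $n$. Let $S$ be the set of sites where the destination receives the packets, and put $\hat Y=(Y,S,W_S)$. Let $T$ be the set of sites with offers, and let $T_c\subseteq T$ be the set with corrupt offers.

For any function $J$ of the relay's observations, product form gives
$$I(XW;\hat YJ)=(1-\gamma)H(J|\hat Y)+\mathcal L,\tag{15}$$
where
$$\mathcal L=I(XW;\hat Y)+\gamma H(J|\hat Y)-H(J|XW).$$

### 5.2 Achievability

Take any $n$ and any law of $X$. Let $W$ be uniform and independent of $X$. The relay keeps a subset $T'$ of its offers and sets $J=(T',a_{T'},V_{T'})$. We consider two rules. Rule 1 keeps an offer of type $a$ at site $i$ when $\mathbb E[\ell_a(X_i,Z_i)|Z]>0$. Rule 2 keeps it when this expectation is nonnegative.

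Under either rule, $I(XW;\hat Y)=nkL/2+I(X;Y)$. The kept packets outside $S$ are independent and uniform given $(\hat Y,T',a_{T'})$, so
$$H(J|\hat Y)\ge\tfrac L2\,\mathbb E|T'|.$$
Given $(X,W)$, the index $J$ is determined by $T'$, $a_{T'}$, $T'\cap T_c$ and the corrupt kept packets. Thus
$$H(J|XW)\le n\big(h_2(r)+r\log2k\big)+\tfrac{\gamma L}2\,\mathbb E\sum_{i\in T'}\big(1-\ell_{a_i}(X_i,Z_i)\big).$$
Since $\gamma rL/2=K$, both rules give
$$\mathcal L\ge nkL/2+I(X;Y)+\mathcal R-n\big(h_2(r)+r\log2k\big).$$

Slepian–Wolf binning of $J$ and random channel coding over many blocks achieve the rate $I(XW;\hat YJ)/n$ at any link rate above $H(J|\hat Y)/n$. Under Rule 1,
$$H(J|\hat Y)/n\le rL/4+h_2(r)+r\log k<R_0$$
for large $L$. Under Rule 2, $H(J|\hat Y)/n\ge3rL/8>R_0$.

Time-share between the rules so that the link rate is $R_0$. Using (15) and taking the supremum over $n$ and the law of $X$, we obtain
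$$C\ge b_1+F-h_2(r)-r\log2k.\tag{16}$$

### 5.3 Converse

Consider an arbitrary code with relay index $J$. We have $H(J|\hat Y)\le nR_0$. By Fano's inequality and (15), it suffices to bound $\mathcal L/n$. Define $\Delta\ge0$ by
$$H(W_S|S)=n(kL/2-\Delta).$$

*Step 1: measuring how much of each packet is forwarded.* Put $\Theta=(Z,T,a_T,T_c)$, so that $H(\Theta)=O(n\log k)$. Let $T_0=(T\cap S)\setminus T_c$. Write $P_i$ and $\mathbb E_i$ for probability and expectation conditioned on $i\in T$. On that event define
$$\Theta_i=(Z,T,a_T,T_c\setminus\{i\},S\setminus\{i\}),$$
$$\mathcal F_i=(\Theta_i,V_{T\setminus\{i\}}),\qquad \mathcal G_i=(J,\Theta_i,V_{T\cap[1,i)},V_{T_0\setminus\{i\}}).$$
Set
$$c_i=L+\log P_i(V_i\mid\mathcal G_i).$$
This is a function of $(\mathcal F_i,V_i)$, and $c_i\le L$. Its negative part satisfies $\mathbb E_ic_i^-\le\mathbb E_i2^{-c_i}\le1$.

The pair $(\Theta,\hat Y)$ determines $V_{T_0}$. Hence
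$$H(J|\hat Y)\le H(\Theta)+I(J;V_{T\setminus T_0}\mid\Theta,S,V_{T_0}).$$
For each value of $(\Theta,S)$, expand the last term by the chain rule in increasing order of sites. We have $T\setminus T_0=T_c\cup(T\setminus S)$. A site in $T_c$ contributes at most $L$. A site in $T\setminus S$ contributes on average at most
$$L-H(V_i\mid\mathcal G_i,\mathbf 1[i\in T_c],\ i\in T\setminus S)\le\mathbb E_ic_i+1.$$
Here we used that $\mathbf 1[i\in S]$ is independent of the other variables involved, and that conditioning on one bit lowers entropy by at most one. Therefore
$$H(J|\hat Y)\le O(n\log k)+nr\gamma L+\frac r2\sum_i(\mathbb E_ic_i+1).\tag{17}$$

Given $(X,W,\Theta,S)$, the corrupt packets are independent and uniform, and all other offered packets are known. The chain rule gives
$$\begin{aligned}H(J|XW)&\ge I(J;V_{T_c}\mid X,W,\Theta,S)\\&\ge\sum_iP(i\in T_c)\big[L-H(V_i\mid\mathcal G_i,\ i\in T_c)\big]\\&\ge r\sum_i\mathbb E_i\big[\mathbf 1[i\in T_c]\,c_i\big].\end{aligned}\tag{18}$$
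The last step bounds entropy by cross-entropy against $P_i(\cdot\mid\mathcal G_i)$.

Let $q_i=c_i^+/L\in[0,1]$. Combining (17), (18) and $\mathbb E_ic_i^-\le1$ gives
$$\gamma H(J|\hat Y)-H(J|XW)\le rL\sum_i\mathbb E_i\Big[\big(\tfrac\gamma2-\mathbf 1[i\in T_c]\big)q_i\Big]+n\,O(\gamma\log k+r).\tag{19}$$

*Step 2: extracting a betting strategy.* Let $\bar q_i(\mathcal F_i)$ be the average of $q_i(\mathcal F_i,v)$ over uniform $v\in\{0,1\}^L$, with $q_i=0$ at arguments of probability zero. A corrupt packet is uniform, so
$$\mathbb E_i\big[\mathbf 1[i\in T_c]\,q_i\big]=\tfrac\gamma2\,\mathbb E_i\big[(1-\ell_{a_i}(X_i,Z_i))\,\bar q_i\big].$$
Under $P_i$, let $t_i$ be the total variation distance between the law of $(\mathcal F_i,W_{i,a_i})$ and the law of $\mathcal F_i$ paired with an independent uniform packet. Corruption has probability at most $\gamma$, so $\mathbb E_iq_i\le\mathbb E_i\bar q_i+\gamma+t_i$. The first term on the right of (19) is therefore at most
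$$K\sum_i\Big(\mathbb E_i\big[\ell_{a_i}(X_i,Z_i)\,\bar q_i\big]+\gamma+t_i\Big).$$

Put $U_0=(T,X_T,W_T)$, and let $U_{0,-i}$ be the same variable with site $i$ omitted. The event $\{i\in T,\ a_i=a\}$ is independent of $(X,W,Z,U_{0,-i})$. On that event, $\mathcal F_i$ is generated from $(Z,U_{0,-i})$ using independent randomness. Since $0\le\bar q_i\le1$, and more side information cannot reduce the best gain,
$$K\sum_i\mathbb E_i\big[\ell_{a_i}(X_i,Z_i)\,\bar q_i\big]\le\mathcal R(U_0).$$
Consequently,
$$\mathcal L\le I(XW;\hat Y)+\mathcal R(U_0)+K\sum_it_i+n\,O(\gamma\log k+r).\tag{20}$$

*Step 3: bounding the redundancy in the packets.* Let $S_\rho$ be an independent random set that contains each site independently with probability $\rho$. Put
$$m(\rho)=\frac1n\sum_i\Big[kL-H\big(W_i\mid X,\ S_\rho\setminus\{i\},\ W_{S_\rho\setminus\{i\}}\big)\Big].$$
This function is nonnegative and nondecreasing. It is the derivative of $\rho kL-H(W_{S_\rho}|X,S_\rho)/n$. Hence
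$$\int_0^{1/2}m(\rho)\,d\rho\le\Delta+\log|\mathcal X|,\qquad\text{so}\qquad m(r)\le4(\Delta+\log|\mathcal X|).$$

Given $a_i$, the variable $\mathcal F_i$ is generated from $(X,T\setminus\{i\},W_{T\setminus\{i\}})$ using independent randomness. Apply data processing and subadditivity of entropy over the $k$ packets. The relative entropy between the two laws defining $t_i$, averaged over $i$, is then at most $m(r)/k$. By Pinsker's and Jensen's inequalities,
$$\frac1n\sum_it_i\le2\sqrt{\frac{\Delta+\log|\mathcal X|}k}.\tag{21}$$

*Step 4: comparison with $F$.* We have
$$I(XW;\hat Y)=n(kL/2-\Delta)+I(X;Y|S,W_S).$$
Neither this quantity nor $\mathcal R(U_0)$ depends on how $S$ and $T$ are coupled. To bound their sum, couple them so that $T\subseteq S$, independently of $(X,W,Y,Z)$.

Let $U=(S,W_S,T,X_T)$. Then $U-X-(Y,Z)$ is a Markov chain, and $U$ determines $U_0$. By (9),
$$I(X;Y|S,W_S)+\mathcal R(U_0)\le I(X;Y|U)+nr\log|\mathcal X|+\mathcal R(U)\le nF+nr\log|\mathcal X|.$$
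Substituting this and (21) into (20) gives
$$\frac{\mathcal L}n\le\frac{kL}2+F-\Delta+2K\sqrt{\frac{\Delta+\log|\mathcal X|}k}+O(\gamma\log k+r).$$
Since $2K\sqrt{\Delta/k}-\Delta\le K^2/k$, we conclude that
$$C\le b_1+F+O\big(k^{-1/2}+\gamma\log k+r\big).\tag{22}$$
Choosing $k$, $\gamma$ and $L$ in that order makes the errors in (16) and (22) at most $\varepsilon$. This proves Proposition 7. ∎

## 6. Proofs of the main results

**Proof of Theorem 1.** Compute $\mathcal T_M$ and $\varepsilon_M$ by Theorem 3. Apply Proposition 6 with accuracy $\varepsilon_M/8$, and then Proposition 7 with a rational accuracy below $\alpha'\varepsilon_M/8$. The resulting channel satisfies
$$|C-b_1-\alpha_0'-\alpha'\operatorname{val}(\mathcal T_M)|\le\alpha'\varepsilon_M/4.$$
We can therefore compute rationals $c_0<c_1$ such that $C\ge c_1$ if $M$ halts, and $C\le c_0$ otherwise.

Grouping $b$ channel uses into one preserves product form and multiplies both the link rate and the capacity by $b$. Choose $b$ so that $bR_0$, $bc_0$ and $bc_1$ are integers, and set $Q=bc_0$. ∎

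**Proof of Corollary 2.** The channels of Theorem 1 embed in the other two classes with the same capacity.

For the diamond channel, give the relay that observes $Y$ a link of rate $\lceil\log|\mathcal Y|\rceil$. Forwarding $Y^n$ is then possible and optimal.

For the general relay channel, give the relay an input $X_r\in\{0,1\}^{R_0}$ and give the destination the output $(Y,X_r)$. Every code for this channel is a primitive code with $J=X_r^n$. Conversely, a primitive code can be run over many blocks with a delay of one block, at arbitrarily small loss of rate.

Suppose that $G$ is upper semicomputable and $|G-C|\le b$ on one of the classes, for some integer $b$. By further grouping, enlarge the gap in Theorem 1 so that $C\ge Q+2b+1$ if $M$ halts and $C\le Q$ otherwise. Then $M$ fails to halt exactly when $G<Q+b+1$. This condition is semidecidable, which contradicts the undecidability of the halting problem. ∎

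## References

1. E. C. van der Meulen, Three-terminal communication channels, *Adv. Appl. Probab.* 3 (1971).
2. T. M. Cover and A. El Gamal, Capacity theorems for the relay channel, *IEEE Trans. Inf. Theory* 25 (1979).
3. T. M. Cover, The capacity of the relay channel, in *Open Problems in Communication and Computation*, Springer, 1987.
4. X. Wu, L. P. Barnes and A. Özgür, "The capacity of the relay channel": solution to Cover's problem in the Gaussian case, *IEEE Trans. Inf. Theory* 65 (2019).
5. J. Liu, Minoration via mixed volumes and Cover's problem for general channels, arXiv:2012.14521.
6. A. El Gamal, A. Gohari and C. Nair, A strengthened cutset upper bound on the capacity of the relay channel and applications, arXiv:2101.11139.
7. B. Schein, *Distributed Coordination in Network Information Theory*, Ph.D. thesis, MIT, 2001.
8. X. Wu, A. Özgür, M. Peleg and S. Shamai, New upper bounds on the capacity of primitive diamond relay channels, *IEEE Information Theory Workshop*, 2019.
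9. D. Gündüz, Yanxiao Liu and Yi Liu, An improved upper bound on the capacity of the primitive diamond relay channel, arXiv:2610.12034.
10. C. H. M. Shiu, Counterexample to a proposed capacity characterization of the relay channel, arXiv:2609.18727.
11. J. Körner, The concept of single-letterization in information theory, in *Open Problems in Communication and Computation*, Springer, 1987.
12. D. Elkouss and D. Pérez-García, Memory effects can make the transmission capability of a communication channel uncomputable, arXiv:1601.06101.
13. C. T. Li, Undecidability of network coding, conditional information inequalities, and conditional independence implication, arXiv:2205.11461.
14. L. Kühne and G. Yashfe, On entropic and almost multilinear representability of matroids, arXiv:2206.03465.
15. M. Agarwal, Non-existence of certain kind of finite-letter mutual information characterization for a class of time-invariant Markoff channels, arXiv:1804.05977.
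16. C. T. Li, First-order theory of probabilistic independence and single-letter characterizations of capacity regions, arXiv:2108.07324.
17. L. Bowen, M. Chapman, A. Lubotzky and T. Vidick, The Aldous–Lyons conjecture I: subgroup tests, arXiv:2408.00110.
18. L. Bowen, M. Chapman and T. Vidick, The Aldous–Lyons conjecture II: undecidability, arXiv:2501.00173.
19. Z. Ji, A. Natarajan, T. Vidick, J. Wright and H. Yuen, MIP\* = RE, arXiv:2001.04383.
20. M. van Dijk, On a special class of broadcast channels with confidential messages, *IEEE Trans. Inf. Theory* 43 (1997).
21. C. Méasson, A. Montanari, T. Richardson and R. Urbanke, The generalized area theorem and some of its consequences, *IEEE Trans. Inf. Theory* 55 (2009).
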